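\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\Env}{\mathsf Q}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title{Quasilinear parabolic equations below the natural exponent:\\ existence, a critical exponent, and non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

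\begin{document}
\maketitle

\begin{abstract}
We study parabolic equations of $p$-Laplace type with data in $L^q$, $q<p$. For $q$ close to $p$ we construct very weak solutions with gradient in $L^q$, for all $1<p<\infty$, for monotone systems with measurable coefficients, in any bounded open set with uniformly $p$-thick complement. This removes the smallness assumptions of Adimurthi, Byun and Kim. We then show that existence does not extend to the whole range $\max\{1,p-1\}<q<p$, even for the $p$-Laplacian. For $p\ne2$ there is an exponent $q_*$ in this range at which generic data admit no solution with gradient in $L^{q_*}$, even locally. In a rectangular box it is the only exceptional exponent. Finally, for $p\neq2$ uniqueness fails for every $q$ in the range.
\end{abstract}

\section{Introduction}

This paper is about the solvability of
\begin{equation}\label{main}
\begin{cases}
u_t-\dv\cA(x,t,\nabla u+h)=-\dv(|f|^{p-2}f)&\text{in }\Om_T=\Om\times(0,T),\\
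u=0&\text{on }\partial_p\Om_T,
\end{cases}
\end{equation}
where $\cA$ is a monotone field with the growth of the $p$-Laplacian, $\Om\subset\R^n$ is bounded and open, and the fields $f,h$ lie in $L^q$ for some $q<p$.

For $q=p$, the theory of monotone operators provides a weak solution. The equation keeps its meaning when $\nabla u\in L^q$ with
\[
s_0:=\max\{1,p-1\}<q<p,
\]
but such a \emph{very weak solution} cannot be tested against itself. The basic question is whether data in $L^q$ always admit a solution with $\nabla u\in L^q$. Existence in the whole range is singled out as a main problem in \cite[Section 1]{ABK}.

In the elliptic case, estimates for $q$ near $p$ go back to Iwaniec and Sbordone \cite{IS} and Lewis \cite{Lew93}. Existence for such $q$ was proved by Bul\'i\v cek and Schwarzacher \cite{BS}, and uniqueness is known in certain grand Sobolev spaces \cite{GIS}. For $p\ne2$ and $q$ near $s_0$, Colombo and Tione \cite{CT} constructed very weak $p$-harmonic functions of infinite energy, and Schikorra \cite{Sch} disproved the $L^q$ estimate; see also \cite{SV}. These counterexamples do not rule out existence.

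In the parabolic case, Kinnunen and Lewis \cite{KL} proved higher integrability of very weak solutions for $q$ near $p$. Bul\'i\v cek, Burczak and Schwarzacher \cite{BBS} obtained well-posedness for operators that are linear at infinity, and noted that existence and uniqueness were open for the $p$-Laplacian. The closest result to ours, and the best we know for general $p$, is that of Adimurthi, Byun and Kim \cite{ABK}. It gives existence for $q$ near $p$ for scalar equations with $p>2n/(n+2)$. It requires $\cA$ to be strongly monotone with small mean oscillation in $x$, $\Om$ to be sufficiently flat in the sense of Reifenberg, and $h$ to be the gradient of a function with a controlled time derivative.

Theorem \ref{thm1} proves existence without these assumptions, and without weighted estimates. Theorem \ref{thm2} answers the question about the whole range in the negative: \emph{for the $p$-Laplacian with $p\ne2$, existence fails at a critical exponent $q_*(n,p)$ in every domain, and in a box it holds at every other exponent.} Theorem \ref{thm3} shows that uniqueness fails however close $q$ is to $p$.

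Several of our tools are borrowed. We use the Lipschitz truncation of \cite{KL,DRW} and the integration over levels of \cite{Lew93}. Truncations that preserve a differential constraint appear in \cite{BDS,Schi}. Our lemmas on Young measures are parabolic versions of results in \cite{KP,FM}, and identifying limits through a div--curl relation for Young measures follows \cite{DHM}. Staircase laminates are due to Faraco \cite{Far}, and ours is modelled on \cite{AFS,CT}; see also \cite{KMSX}. The stability of an estimate under a change of exponent is in the spirit of \cite{YZ}. The main new step is a dichotomy (Lemmas \ref{dich} and \ref{rigid}). At each exponent, either convex integration solves the equation for all data, or oscillating solutions with bounded data have finite energy.

The paper is arranged as follows. Sections \ref{s2} and \ref{s3} contain assumptions, notation and standard facts, and Section \ref{s4} states the theorems. Section \ref{s5} contains the a priori estimates and Section \ref{s6} the compactness theory, from which Theorem \ref{thm1} is deduced in Section \ref{s7}. The dichotomy is proved in Section \ref{s8} and applied in Sections \ref{s9} and \ref{s10}.

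\section{Preliminaries}\label{s2}

Throughout, $n,N\ge1$, $1<p<\infty$, $z=(x,t)$, and $u$ takes values in $\R^N$.

\subsection{Assumptions on the nonlinear structure}
The map $\cA:\Om_T\times\R^{N\times n}\to\R^{N\times n}$ is measurable in $z$, continuous in $\zeta$, and satisfies
\begin{equation}\label{struct}
\langle\cA(z,\zeta)-\cA(z,\zeta'),\zeta-\zeta'\rangle\ge0,\qquad
\langle\cA(z,\zeta),\zeta\rangle\ge\Lambda_0|\zeta|^p,\qquad
|\cA(z,\zeta)|\le\Lambda_1|\zeta|^{p-1}
\end{equation}
with $\Lambda_0,\Lambda_1>0$. The model is $A(\zeta)=|\zeta|^{p-2}\zeta$. We write $\Gamma(a,b)=\langle A(a)-A(b),a-b\rangle$ and recall that
\begin{equation}\label{gap}
\Gamma(a,b)\ge c(|a|+|b|)^{p-2}|a-b|^2,\qquad |b|^q\le C\big(1+|a|^q+\Gamma(a,b)\big)\quad(1\le q\le p).
\end{equation}
The second inequality follows from the first by considering whether $|b|\ge2|a|$.

\subsection{Structure of $\Om$}
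\begin{definition}\label{thick}
The complement of $\Om$ is \emph{uniformly $p$-thick} with constant $b_0>0$ if
\[
\operatorname{cap}_p(\overline B_r(x)\setminus\Om,B_{2r}(x))\ge b_0\operatorname{cap}_p(\overline B_r(x),B_{2r}(x))\qquad\text{for all }x\notin\Om,\ r>0.
\]
\end{definition}
This holds for bounded Lipschitz and Reifenberg flat domains, and for every $\Om$ when $p>n$.

\subsection{Very weak solutions}
\begin{definition}
Let $s_0<q<p$ and $f,h\in L^q(\Om_T)$. A \emph{very weak solution of class $q$} of \eqref{main} is a function $u\in L^q(0,T;W^{1,q}_0(\Om))$ such that
\[
\int_{\Om_T}-u\cdot\varphi_t+\langle\cA(z,\nabla u+h)-A(f),\nabla\varphi\rangle=0\qquad\text{for all }\varphi\in C_c^\infty(\Om\times(-\infty,T)).
\]
\end{definition}

\subsection{Notation}
Cubes $Q_r$ are open balls of the metric $\max\{|x|_\infty,|t|^{1/2}\}$. Distances in $\R^{n+1}$, Lipschitz constants $\Lip$, and the uncentred maximal function $\mathcal M$ refer to this metric. For $Z=(\xi,\sigma)\in\V:=\R^{N\times n}\times\R^{N\times n}$ put
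\[
[Z]=|\xi|+|\sigma|^{1/(p-1)},\qquad \pi(Z)=\langle\xi,\sigma\rangle,\qquad D_\la Z=(\la\xi,\la^{p-1}\sigma).
\]
Then $[Z+Y]\le C([Z]+[Y])$, $|\pi(Z)|\le[Z]^p$ and $|Z|\le2(1+[Z]^{s_0})$. We write $\LL^q=L^q\times L^{q/(p-1)}$ for the space of fields with $[Z]\in L^q$.

A \emph{pair} is a locally integrable field $Z=(\nabla w,G)$ with $w_t=\dv G$, and $w$ is its \emph{potential}. It is a \emph{test pair in $U$} if $w,G\in C_c^\infty(U)$. Test pairs satisfy $\int Z=0$ and $\int\pi(Z)=0$. Pairs are preserved by orthogonal changes of $x$, by $Z\mapsto Z(kx,k^2t)$, and by
\begin{equation}\label{scale}
(w,G)\mapsto\big(aw(x,bt/a),\,bG(x,bt/a)\big),\qquad a,b>0.
\end{equation}
The last map acts on values as $(\xi,\sigma)\mapsto(a\xi,b\sigma)$. It allows us to normalize any level $[Z]=\la$ to $\la=1$.

A direction $(\xi,\sigma)\in\V$ is \emph{admissible} if $\xi=0$, or if $\xi=a\otimes e$ and $\sigma e=0$ for a unit vector $e$. Coordinate directions are admissible. For $N=1$, admissibility means $\pi(Z)=0$, and we set
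\[
K_a=\{(\xi,aA(\xi)):\xi\in\R^n\},\qquad a>0.
\]

\section{Some standard lemmas}\label{s3}

Part (i) below is the parabolic Poincar\'e inequality. Part (ii) combines the self-improvement of thickness \cite{Lew88} with Maz'ya's capacitary inequality; see \cite{Haj}.

\begin{lemma}\label{poinc}
\textup{(i)} A pair on $Q_r$ satisfies $\fint_{Q_r}|w-w_{Q_r}|\le Cr\fint_{Q_r}|Z|$.

\textup{(ii)} Under Definition \ref{thick} there are $s\in(s_0,p)$ and $C$, depending on $n,N,p,b_0$, such that $\fint_{B_r(x)}|w|\le Cr(\fint_{B_r(x)}|\nabla w|^s)^{1/s}$ for all $x\notin\Om$, $r>0$ and $w\in W_0^{1,p}(\Om)$ extended by zero.
\end{lemma}

\begin{lemma}[Whitney covering, see \cite{DRW}]\label{whit}
An open set $O\subset\R^{n+1}$ of finite measure is a union of cubes $Q_j$ of radii $r_j\simeq\dist(Q_j,O^c)$ such that the cubes $10Q_j$ lie in $O$ and have bounded overlap, and $r_i\le2r_j$ when $Q_i\cap Q_j\neq\emptyset$. There is a partition of unity $\psi_j\in C_c^\infty(Q_j)$ on $O$ with $r_j|\nabla\psi_j|+r_j^2|\partial_t\psi_j|\le C$.
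\end{lemma}

\begin{lemma}[{\cite[Theorem 2.31]{Dac}}]\label{sep}
A finite function $g$ that is convex in each coordinate is locally bounded. If $0\le g\le S$ on $B_{2R}$, then $g$ is $CS/R$-Lipschitz on $B_R$.
\end{lemma}

By mollification and integration by parts, every periodic pair $Z\in\LL^p$ satisfies
\begin{equation}\label{dc}
\fint\pi(Z)=\pi\Big(\fint Z\Big).
\end{equation}

\begin{lemma}\label{energy}
\textup{(i)} If \eqref{struct} holds on $\Om\times(0,\infty)$ and $f,h$ are bounded and vanish for $t>T$, then \eqref{main} has a weak solution $u\in L^p(0,\infty;W_0^{1,p}(\Om))$.

\textup{(ii)} Let $N=1$, $\xi\in\R^n$, and let $R$ be a bounded $\V$-valued field, periodic with respect to a box. There is a unique pair $W\in\LL^p$ with the same periods whose first component has mean $\xi$ and which satisfies $W-R\in K_1$ a.e.
\end{lemma}
\begin{proof}
Part (i) is the monotone operator method in $W_0^{1,p}\cap L^2$ \cite[Chapter 2]{Lions}. In (ii), absorb $\xi$ into $R$. Take Galerkin solutions $u_j$ among trigonometric polynomials in $(x,t)$ with zero spatial mean. Since $\partial_t$ is skew, they exist by Brouwer's theorem, are bounded, and their fluxes satisfy $\fint\langle G_j,\nabla u_j\rangle=0$. A weak limit is a pair and satisfies the same identity by \eqref{dc}, so Minty's argument applies. Uniqueness follows from \eqref{dc} and strict monotonicity.
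\end{proof}

\section{Main theorems}\label{s4}

\begin{theorem}\label{thm1}
Let $\cA$ satisfy \eqref{struct} and let $\Om$ have uniformly $p$-thick complement. There are $\beta_0\in(0,p-s_0)$ and $C$, depending only on $n,N,p,\Lambda_0,\Lambda_1,b_0$, with the following property. For $p-\beta_0\le q<p$ and $f,h\in L^q(\Om_T)$, problem \eqref{main} has a very weak solution of class $q$ with
\begin{equation}\label{CZ}
\int_{\Om_T}|\nabla u|^q\le C\int_{\Om_T}\big(|f|^q+|h|^q\big).
\end{equation}
If $p>2n/(n+2)$, then also $u\in L^2(\Om_T)$.
\end{theorem}

For $a,b,y>0$ set
\begin{equation}\label{Theta}
\Theta(a,b,y)=\frac1{1+(y/b)^{1/(p-1)}}+\frac{(p-1)y}{a+y},\qquad \bar q(p)=\sup_{y>0}\Theta(1,1,y).
\end{equation}
The number $\bar q(p)$ is the threshold of \cite{CT,Sch}. It exceeds $s_0$ when $p\ne2$: take $y$ small if $p<2$ and large if $p>2$.

\begin{theorem}\label{thm2}
Let $N=1$, $\cA=A$ and $p\ne2$. There is $q_*=q_*(n,p)\in[\bar q(p),p)$ such that the following hold.
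\begin{itemize}
\item[\textup{(a)}] If $s_0<q<q_*$, then for every $\Om$ and all $f,h\in L^q(\Om_T)$, problem \eqref{main} has infinitely many continuous very weak solutions of class $q$.
\item[\textup{(b)}] Let $\Om$ be arbitrary and $h=0$. For all $f$ in a residual subset of $L^{q_*}(\Om_T)$, there is no nonempty open $U\subset\Om_T$ in which the equation has a distributional solution with $\nabla u\in L^{q_*}(U)$.
\item[\textup{(c)}] If $q_*<q<p$ and $\Om$ is a rectangular box, then for all $f,h\in L^q(\Om_T)$ there is a very weak solution of class $q$ satisfying \eqref{CZ} with $C=C(n,p,q)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm3}
Let $N=1$, $\cA=A$, $p\ne2$ and $h=0$. For every $\Om$ and every $q\in(s_0,p)$ there is $f\in L^q(\Om_T)$ for which \eqref{main} has two different continuous very weak solutions of class $q$.
\end{theorem}

\begin{remark}
The $p$-Laplacian in a ball satisfies all hypotheses of \cite{ABK}. By (b), neither their theorem nor Theorem \ref{thm1} extends to all $q\in(s_0,p)$. We do not determine the value of $q_*$, and we prove (c) only for boxes.
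\end{remark}

\section{A priori estimates}\label{s5}

A \emph{Dirichlet pair} is a pair on $\Om\times\R$ with $w\in L^p(\R;W_0^{1,p}(\Om))$ and $G\in L^{p'}$, extended by zero, where $\Om$ is as in Definition \ref{thick}. For such pairs, $s$ is the exponent of Lemma \ref{poinc}. For test pairs, $s\in(s_0,p)$ is arbitrary. In both cases put
\[
m(\la)=\la^{-s}\int_{\{[Z]>\la\}}[Z]^s.
\]

\subsection{Lipschitz truncation at level one}\label{lip}
Let $\ell=s$ for a Dirichlet pair. For a test pair let $\ell=1$ and $\Om=\R^n$. Set
\[
\tau_\ell(Z)=(|\xi|-1)_+^\ell+(|\sigma|-1)_+,\qquad O=\{\mathcal M\tau_\ell(Z)>1\}.
\]
Then $|Z|\le C$ a.e.\ on $O^c$, and
\begin{equation}\label{badset}
|O|\le C\int\tau_\ell(Z)\le Cm(1).
\end{equation}
Cover $O$ as in Lemma \ref{whit}. Call $Q_j$ interior if $Q_j\subset\Om\times\R$. Put $w_j=w_{Q_j}$ in that case and $w_j=0$ otherwise, and define
\[
v=w-\sum_j\psi_j(w-w_j),\qquad \omega_j=G\nabla\psi_j-(w-w_j)\partial_t\psi_j .
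\]

By Lemma \ref{poinc}, $\fint_Q|w-w_Q|\le Cr$ for each cube $Q$ of radius $r$ a fixed dilate of which meets $O^c$. Here $w_Q$ may be replaced by $0$ if $Q\not\subset\Om\times\R$. By telescoping, the averages of $w$ converge at every $z\in O^c$. Their limit $w(z)$ is $C$-Lipschitz on $O^c$ and satisfies $|w_j-w(z)|\le C\dist(z,Q_j)$. Thus $v$, which equals $w$ on $O^c$ and $\sum\psi_jw_j$ on $O$, is a Whitney extension, and
\[
\Lip v\le C,\qquad v=0\ \text{outside }\Om\times\R,\qquad |v_t|\le C/r_j\ \text{on }Q_j.
\]
Also $\|\omega_j\|_1\le C|Q_j|/r_j$. For interior cubes, testing the equation with $\psi_j$ gives $\int\omega_j=0$. Hence every Lipschitz $\varphi$ that vanishes outside $\Om\times\R$ satisfies
\begin{equation}\label{atoms}
\sum_j\Big|\int\omega_j\cdot\varphi\Big|\le C|O|\Lip\varphi .
\end{equation}
Summing the identities $\partial_t(\psi_j(w-w_j))=\dv(\psi_jG)-\omega_j$ gives
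\begin{equation}\label{veq}
v_t-\dv(G\chi_{O^c})=\sum_j\omega_j\qquad\text{in }\mathcal D'(\Om\times\R).
\end{equation}

\subsection{Consequences}
\begin{lemma}\label{level}
Dirichlet pairs and test pairs satisfy $\big|\int_{\{[Z]\le\la\}}\pi(Z)\big|\le C\la^pm(\la)$ for all $\la>0$.
\end{lemma}
\begin{proof}
Take $\la=1$. By \eqref{atoms} and \eqref{veq},
\[
\Big|-\int v\cdot\varphi_t+\int_{O^c}\langle G,\nabla\varphi\rangle\Big|\le C|O|\Lip\varphi .
\]
This extends to compactly supported $\varphi$ that are Lipschitz in the Euclidean sense and vanish outside $\Om\times\R$: replace each component by $\operatorname{sgn}\varphi\,(|\varphi|-\delta)_+$ and mollify.

Take $\varphi=\theta\,(\theta v)_\ve$. Here $\theta(t)$ is a cutoff equal to $1$ on $(-R,R)$, supported in $(-2R,2R)$, with $|\theta'|\le C/R$, and $(\cdot)_\ve$ is mollification in $t$ with an even kernel. Since $v$ is bounded, $\Lip\varphi\le C$ for large $R$. By symmetry $\int\theta v\cdot\partial_t(\theta v)_\ve=0$, so $\int v\cdot\varphi_t\to\int\theta\theta'|v|^2$ as $\ve\to0$. This tends to $0$ as $R\to\infty$, because $v\in L^p\cap L^\infty$ has bounded spatial support.

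As $\nabla v=\nabla w$ a.e.\ on $O^c$, we obtain $|\int_{O^c}\pi(Z)|\le C|O|$. The sets $O^c$ and $\{[Z]\le1\}$ differ by a set of measure at most $Cm(1)$, on which $\pi(Z)$ is bounded.
\end{proof}

\begin{lemma}\label{trunc}
For a test pair $Z$ and $\la>0$ there are a bounded open set $O'$ and a test pair $Z'$ in $O'$ such that
\[
[Z-Z']\le C\la\ \text{ everywhere},\qquad |O'|\le C\int\tau_1(D_{1/\la}Z)\le Cm(\la).
\]
\end{lemma}
\begin{proof}
Take $\la=1$. We first regroup the $\omega_j$ into bounded functions. For intersecting $Q_i,Q_j$ put
\[
c_{ij}=\int\psi_i\omega_j,\qquad \phi_{ij}=\frac{\chi_{Q_i\cup Q_j}}{|Q_i\cup Q_j|},\qquad \omega_{ij}=\psi_i\omega_j-c_{ij}\phi_{ij}.
\]
Each $\omega_{ij}$ has mean zero and $L^1$ norm at most $C|Q_j|/r_j$. Since $\sum_i\omega_i=v_t$ on $O$,
\[
\tilde\omega_j:=\omega_j-\sum_i(\omega_{ij}-\omega_{ji})=\psi_jv_t+\sum_i(c_{ij}-c_{ji})\phi_{ij}.
\]
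So $\tilde\omega_j$ has mean zero, is supported in $5Q_j$, and is bounded by $C/r_j$. The series $\sum_{i,j}\int\omega_{ij}\cdot\varphi$ converges absolutely for Lipschitz $\varphi$. By antisymmetry, $\sum\tilde\omega_j=\sum\omega_j$ as distributions.

Let $\eta_j(x)$ be a standard bump of integral one adapted to $5Q_j$, and put $a_j=\eta_j\int_{-\infty}^t\int\tilde\omega_j\,dx\,dt'$. Then $\tilde\omega_j-\partial_ta_j$ has zero spatial mean at each time. Integrating one variable at a time, we write it as $-\dv B_j$. Both $a_j$ and $B_j$ vanish outside $5Q_j$, and $|\nabla a_j|+|B_j|\le C$.

By \eqref{veq}, the potential $v-\sum a_j$ and the flux $G\chi_{O^c}-\sum B_j$ form a pair $\tilde Z$ with $|\tilde Z|\le C$. They coincide with $w$ and $G$ on $O^c$. Since $\mathcal M\tau_1(Z)$ is continuous and vanishes at infinity, $\overline O$ is a compact subset of $O':=\{\mathcal M\tau_1(Z)>1/2\}$. Take for $Z'$ a sufficiently fine mollification of $Z-\tilde Z$.
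\end{proof}

\begin{lemma}\label{absorb}
Let $0\le\kappa\le X$ be measurable functions on a $\sigma$-finite measure space such that
\begin{equation}\label{abshyp}
\int_{\{X\le\la\}}X^\gamma\le C_1\int_{\{X\le\la\}}\kappa^\gamma+C_1\la^{\gamma-s}\int_{\{X>\la\}}X^s\qquad\text{for a.e. }\la>0.
\end{equation}
Let $s<q<\gamma$ with $2C_1(\gamma-q)\le q-s$, and let $\Psi_L(t)=\min\{L^{q-\gamma}t^\gamma,t^q\}$ for $L>0$. Then $\int\Psi_L(X)\le2C_1\int\Psi_L(\kappa)$ whenever the left side is finite.
\end{lemma}
\begin{proof}
Multiply \eqref{abshyp} by $(\gamma-q)\la^{q-\gamma-1}$ and integrate over $\la>L$. This gives
\[
\int\Psi_L(X)\le C_1\int\kappa^\gamma\max\{X,L\}^{q-\gamma}+C_1\frac{\gamma-q}{q-s}\int_{\{X>L\}}X^q\le C_1\int\Psi_L(\kappa)+\frac12\int\Psi_L(X).\qedhere
\]
\end{proof}

\begin{remark}\label{coer}
If $[Z]^p\le C_0\pi(Z)+\kappa^p$, then also $[Z]^p\le C_0\pi(Z)+(C_0+1)\min\{\kappa,[Z]\}^p$. So Lemma \ref{level} yields \eqref{abshyp} with $X=[Z]$, $\gamma=p$, and $\min\{\kappa,X\}$ in place of $\kappa$.
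\end{remark}

\section{Compactness theory}\label{s6}

The \emph{law} of a field on $U$ is the image of normalized Lebesgue measure on $U$. Consider the laws of $Z_0+Y$ on $Q_1$, where $Z_0\in\V$ and $Y$ is a test pair in $Q_1$. Let $\cY$ be their closure under weak convergence together with convergence of first moments. We write $\bar\nu$ for the barycentre of $\nu$, and $\cY_q$ for the set of $\nu\in\cY$ with $\int[Z]^q\,d\nu<\infty$. If $q>s_0$, a weak limit of elements of $\cY$ with bounded $q$-moments lies in $\cY_q$.

A law of $Z_0+Y$ on another bounded open set $U$ can be approximated in total variation by such laws on $Q_1$ with the same range. Indeed, replace $U$ by a finite union of cubes containing the support of $Y$, and nearly fill $Q_1$ with disjoint rescaled copies of it. Hence $\cY$ is invariant under translations, under $O(n)$, and, by \eqref{scale}, under $(\xi,\sigma)\mapsto(a\xi,b\sigma)$ for $a,b>0$.

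\begin{lemma}\label{approx}
Let $s_0<q\le p$ and $\nu\in\cY_q$. There are test pairs $Y_k$ in $Q_1$ such that $\fint_{Q_1}\phi(\bar\nu+Y_k)\to\int\phi\,d\nu$ for every continuous $\phi$ with $|\phi|\le C(1+[\,\cdot\,]^q)$. In particular,
\begin{equation}\label{dcnu}
\int\pi\,d\nu=\pi(\bar\nu)\qquad\text{for }\nu\in\cY_p.
\end{equation}
\end{lemma}
\begin{proof}
Assume $\bar\nu=0$, and take test pairs $Z_k$ whose laws converge to $\nu$ with their first moments. Put $\ve_\la=\int_{\{[Z]>\la\}}[Z]^q\,d\nu$. Lemma \ref{trunc} gives $Z_k'$ and $O_k'$ with
\[
\limsup_k|O_k'|\le C\int\tau_1(D_{1/\la}Z)\,d\nu\le C\ve_\la\la^{-q}.
\]
Let $\nu^\la$ be a weak limit of the laws of $Z_k-Z'_k$ on $Q_1\cup O_k'$. All these laws are supported in $\{[Z]\le C\la\}$, and $\nu^\la$ is within $C\ve_\la\la^{-q}$ of $\nu$ in total variation. So $\nu^\la\to\nu$ weakly and with $q$-moments as $\la\to\infty$. A diagonal sequence completes the proof.
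\end{proof}

\begin{lemma}\label{local}
Let $q>s_0$, and let $Z_k$ be pairs bounded in $\LL^q(U)$ that generate the Young measure $(\nu_z)$. Then $\nu_z\in\cY_q$ for a.e.\ $z$.
\end{lemma}
\begin{proof}
The fields $Z_k=(\xi_k,\sigma_k)$ are locally bounded in $L^r$ with $r=q/s_0>1$, and satisfy
\[
(\partial_t-\Delta)\xi_k=\nabla\dv(\sigma_k-\xi_k).
\]
So does their weak limit. Subtracting it, we may assume $Z_k\rightharpoonup0$.

Fix a cube $Q\Subset U$, and let $\Phi_k$ be the heat potential of $\chi_Q(\sigma_k-\xi_k)$. By the parabolic Calder\'on--Zygmund estimate, $\partial_t\Phi_k$ and $\nabla^2\Phi_k$ are bounded in $L^r(Q)$, and $\Phi_k,\nabla\Phi_k\to0$ in $L^r(Q)$. For any $\Phi$, the field
\[
\mathcal P\Phi=(\nabla\dv\Phi,\ \partial_t\Phi-\Delta\Phi+\nabla\dv\Phi)
\]
is a pair with potential $\dv\Phi$. In $Q$, both components of $Z_k-\mathcal P\Phi_k$ equal $\xi_k-\nabla\dv\Phi_k$. This function is caloric and weakly null, so it tends to $0$ locally uniformly.

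Hence $\mathcal P(\eta\Phi_k)-\eta Z_k\to0$ in $L^r$ for every $\eta\in C_c^\infty(Q)$. After mollification, the $\mathcal P(\eta\Phi_k)$ are test pairs in $Q$. Letting $k\to\infty$ and then $\eta\uparrow\chi_Q$ gives $\fint_Q\nu_z\,dz\in\cY$. Now shrink $Q$ to a Lebesgue point. The $q$-moments are finite by Fatou's lemma.
\end{proof}

Applied to $Z(kx,k^2t)$, the lemma shows that the law of a periodic pair in $\LL^q$ belongs to $\cY_q$. Applied to $(0,\sigma)\eta(kt)$ and $(a\otimes e,\sigma)\eta(ke\cdot x)$, with $\eta$ a periodic step function, it shows that $\theta\delta_{Z_1}+(1-\theta)\delta_{Z_2}\in\cY$ whenever $Z_1-Z_2$ is admissible.

\begin{lemma}\label{improve}
For each $C_0>0$ there is $\beta=\beta(n,N,p,C_0)\in(0,p-s_0)$ with the following property. Let $q\ge p-\beta$, and let $\nu\in\cY_q$ be supported in the graph of a continuous monotone map $\mathcal B$. Suppose that $[Z]^p\le C_0\pi(Z)+\kappa^p$ on this graph, for some constant $\kappa$. Then $\bar\nu$ lies in the graph.
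\end{lemma}
\begin{proof}
Translate $\nu$ to have barycentre $0$. By Young's inequality, the hypothesis persists with a new $\kappa$ and with $C_0$ multiplied by a constant depending only on $p$. Take $s=(s_0+p)/2$. By Lemma \ref{approx}, Lemma \ref{level} holds for $\nu$ at each $\la$ with $\nu\{[Z]=\la\}=0$. For small $\beta$, Remark \ref{coer} and Lemma \ref{absorb} give
\[
\int\min\{[Z]^p,L^{p-q}[Z]^q\}\,d\nu\le C\kappa^p.
\]
Letting $L\to\infty$ shows $\nu\in\cY_p$. Return to the original $\nu$ and write $\bar\nu=(\bar\xi,\bar\sigma)$. By \eqref{dcnu},
\[
\langle\bar\sigma-\mathcal B(\zeta),\bar\xi-\zeta\rangle=\int\langle\sigma-\mathcal B(\zeta),\xi-\zeta\rangle\,d\nu\ge0\qquad\text{for all }\zeta.
\]
Letting $\zeta\to\bar\xi$ from each direction gives $\bar\sigma=\mathcal B(\bar\xi)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s7}

\begin{description}
\item[Approximation.] Put $\cA=A$ and $f=h=0$ for $t>T$. Let $f_k=f\chi_{\{|f|\le k\}}$ and $h_k=h\chi_{\{|h|\le k\}}$, and let $u_k$ be given by Lemma \ref{energy}(i). Extended by zero to $t<0$, the field
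\[
Z_k=\big(\nabla u_k,\ \cA(z,\nabla u_k+h_k)-A(f_k)\big)
\]
is a Dirichlet pair. By \eqref{struct}, $[Z_k]^p\le C_0\pi(Z_k)+\kappa^p$ with $\kappa=C(|f|+|h|)$. Since $Z_k\in\LL^p$, Remark \ref{coer} and Lemma \ref{absorb} apply for every $L$ when $\beta_0$ is small. Letting $L\to0$ gives
\begin{equation}\label{unif}
\int[Z_k]^q\le C\int_{\Om_T}(|f|^q+|h|^q).
\end{equation}

\item[Passage to the limit.] Along a subsequence, $Z_k\rightharpoonup(\nabla u,G)$ in $\LL^q$ and $Z_k$ generates a Young measure $(\nu_z)$ on $\Om_T$. For a.e.\ $z$, the measure $\nu_z$ lies in $\cY_q$ by Lemma \ref{local}, and it is supported in the graph of $\xi\mapsto\cA(z,\xi+h(z))-A(f(z))$. For small $\beta_0$, Lemma \ref{improve} gives $G=\cA(z,\nabla u+h)-A(f)$. So $u$ is a very weak solution, and \eqref{CZ} follows from \eqref{unif}.

\item[Square integrability.] Let $p>2n/(n+2)$ and take $q>2n/(n+2)$. In this step, constants may depend on $\Om$ and the data. Let $v$ be the truncation of $u_k$ from Section \ref{lip}, taken at level $\la$. By \eqref{badset} and \eqref{unif},
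\[
|\{v\ne u_k\}|\le C\la^{-q},\qquad \int|\nabla v|^q\le C.
\]
If $|v(z)|=\mu>0$, the Lipschitz bound gives $|v|\ge\mu/2$ on a cylinder of radius $\rho=c\mu/\la$ and duration $\rho^2\la^{2-p}$. The embedding $W_0^{1,q}\subset L^2$ on time slices yields $\mu^q\rho^{nq/2+2}\la^{2-p}\le C$. This means $\mu\le C\la^\vartheta$ with $\vartheta=(nq+2p)/(nq+2q+4)$. Hence $u_k$ is bounded in weak $L^{q/\vartheta}$. As $q\to p$, we have $q/\vartheta\to p+4/(n+2)>2$. So $u\in L^2(\Om_T)$ for small $\beta_0$. \qed
\end{description}

\section{Flexibility and rigidity}\label{s8}

\subsection{Envelopes and convex integration}
Let $s_0<q<p$. For continuous $\phi$ with $0\le\phi\le C(1+[\,\cdot\,]^q)$ put
\[
\Env\phi(Z)=\inf\Big\{\fint_{Q_1}\phi(Z+Y):Y\text{ a test pair in }Q_1\Big\}.
\]
Then Jensen's inequality holds:
\begin{equation}\label{jensen}
\Env\phi(\bar\nu)\le\int\Env\phi\,d\nu\qquad\text{for }\nu\in\cY_q.
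\end{equation}
To see this, take a sequence $(Y_i)$ that is uniformly dense among test pairs. The continuous functions $\phi_j=\min_{i\le j}\fint\phi(\cdot+Y_i)$ decrease to $\Env\phi$. Given a test pair $Y$, divide $Q_1$ into small cubes and add on each a rescaled copy of the best $Y_i$ with $i\le j$. This shows $\Env\phi(Z)\le\fint\phi_j(Z+Y)$. Now use Lemma \ref{approx} and let $j\to\infty$. In particular, $\Env\phi$ is convex along admissible directions.

Let $K\subset\V$ be nonempty, closed and invariant under all $D_\la$. Put $d(Z)=\inf_{X\in K}[Z-X]$, and let $Z_K$ be a point where the infimum is attained. Define
\[
g_{q,M}=\Env\big([\,\cdot\,]^q+Md^q\big),\qquad c_q=\sup_{M>0}g_{q,M},\qquad \cH_q=\{c_q<\infty\}.
\]
These functions satisfy \eqref{jensen}, are $q$-homogeneous under $D_\la$, and are at most $[\,\cdot\,]^q$ on $K$. By \eqref{jensen} and weak compactness, \emph{$\cH_q$ is the set of barycentres of the measures in $\cY_q$ supported in $K$.} In particular, $\cH_q$ shrinks as $q$ grows. If $\cH_q=\V$, then $c_q\le C[\,\cdot\,]^q$ by Lemma \ref{sep}.

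Suppose that $g$ is convex along admissible directions and $0\le g\le S(1+[\,\cdot\,]^p)$. Lemma \ref{sep} also gives
\begin{equation}\label{near}
g(X)\le g(X_K)+S\big(\ve+C_\ve d(X)^q\big)\qquad\text{for }[X]=1,\ \ve>0,
\end{equation}
where $C_\ve$ is independent of $g$ and $q$.

\begin{lemma}\label{ci}
Suppose $\cH_q=\V$. Let $U$ be bounded and open, $Z^0\in\LL^q(U)$ and $\eta>0$. There are test pairs $Y_j$ in $U$, with potentials $w_j$, such that $\sum\|w_j\|_\infty<\eta$, the series $\sum Y_j$ converges in $\LL^q$, and $Z^0+\sum Y_j\in K$ a.e.
\end{lemma}
\begin{proof}
For $[X]=1$ apply \eqref{near} to $g=\sup_M\Env([\,\cdot-X]^q+Md^q)$. This function is at most $C(1+c_q)$, and $g(X_K)\le d(X)^q$. By homogeneity, for all $X\in\V$ and $\ve,\delta>0$ there is a test pair $Y$ with
\[
\fint[Y]^q\le\ve[X]^q+C_\ve d(X)^q+\delta,\qquad \fint d(X+Y)^q\le\delta.
\]
Given $Z\in\LL^q(U)$, approximate it by a step function on finitely many disjoint cubes. Fill each cube with small copies of the corresponding $Y$. We obtain a test pair $Y$ in $U$, with arbitrarily small potential, such that
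\begin{equation}\label{step}
\int_U[Y]^q\le\ve\int_U[Z]^q+C_\ve\int_Ud(Z)^q+\delta,\qquad\int_Ud(Z+Y)^q\le\delta.
\end{equation}

Define $Z^{j+1}=Z^j+Y_j$ by \eqref{step}, with parameters $\ve_j$ and $\delta_j\le1$, where $\ve_0=1$. As long as $\int[Y_i]^q\le2^{-i}$ for $1\le i<j$, we have $\int[Z^j]^q\le B$, with $B$ independent of $j$ and of the remaining parameters. Choose $\ve_j=2^{-j}/(3B)$ for $j\ge1$, and $3\delta_j=\min\{2^{-j},2^{-j-1}/C_{\ve_{j+1}}\}$ for $j\ge0$. By induction, $\int[Y_j]^q\le2^{-j}$ for all $j\ge1$. So $Z^j$ converges in $\LL^q$, and $d(Z^j)\to0$ in $L^q$.
\end{proof}

\begin{lemma}\label{open}
If $\cH_q=\V$, then $\cH_{q'}=\V$ for some $q'\in(q,p)$.
\end{lemma}
\begin{proof}
Let $c_q\le C_0[\,\cdot\,]^q$, and choose $\ve,\delta>0$ with $\ve(C_0+1)+C_\ve\delta\le\frac12$. Each $Z$ with $[Z]\le1$ has a test pair $Y$ such that
\[
\fint[Z+Y]^q<C_0+1,\qquad\fint d(Z+Y)^q<\delta.
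\]
These strict inequalities persist for nearby $Z$ and nearby exponents. By compactness, they can be achieved with a single exponent $q'>q$ for all $[Z]\le1$.

Put $g=g_{q',M}$ and $S=\sup_{[Z]\le1}g<\infty$. By \eqref{near} and homogeneity,
\[
g\le C[\,\cdot\,]^{q'}+S\big(\ve[\,\cdot\,]^{q'}+C_\ve d^{q'}\big).
\]
Now \eqref{jensen} gives $S\le C(C_0+1)+S/2$. So $S$ is bounded independently of $M$.
\end{proof}

\subsection{A staircase}
In the rest of this section $N=1$.

\begin{lemma}\label{stair}
Let $q<\Theta(a,b,y)$. There is $C$ with the following property. If $g:\V\to[0,\infty)$ is convex along admissible directions and $g(D_\la Z)\le\la^qg(Z)$ for all $\la\ge1$, then
\[
\sup_{[Z]\le1}g\le C\sup\{g(Z):Z\in K_a\cup K_b,\ C^{-1}\le|\xi|\le C\}.
\]
\end{lemma}
\begin{proof}
Call the last supremum $S$. Fix a unit vector $e$ and identify $(x_1,x_2)\in\R^2$ with $(x_1e,x_2e)$. Horizontal and vertical directions are admissible. Let $\alpha=(y/b)^{1/(p-1)}$ and $\la>1$.

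Split $(1,-y)$ horizontally into $(-\alpha,-y)\in K_b$ and $(\la,-y)$. Split the latter vertically into $(\la,a\la^{p-1})\in K_a$ and $D_\la(1,-y)$. The last point receives the weight
\[
\theta(\la)=\frac{1+\alpha}{\la+\alpha}\cdot\frac{a\la^{p-1}+y}{(a+y)\la^{p-1}},
\]
so $g(1,-y)\le S+\la^q\theta(\la)\,g(1,-y)$. At $\la=1$, the function $\la^q\theta(\la)$ has value $1$ and derivative $q-\Theta(a,b,y)<0$. Choosing $\la$ near $1$ gives $g(1,-y)\le CS$.

The same holds at $(-1,y)$, and $\pm(1,a)\in K_a$. Hence $g\le CS$ on the rectangle $|x_1|\le1$, $|x_2|\le\min\{a,y\}$, for every $e$. For a general $Z$ with $\xi\neq0$, let $\sigma^\perp$ be the component of $\sigma$ orthogonal to $\xi$. Then $Z$ is the midpoint of the admissible segment from $(0,\sigma+\sigma^\perp)$ to $(2\xi,\sigma-\sigma^\perp)$, and both endpoints have parallel components. So $g\le CS$ near the origin, and the scaling hypothesis completes the proof.
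\end{proof}

Note that
\begin{equation}\label{contrast}
\Theta(a,b,\sqrt{ab})\to p\qquad\text{as }b/a\to\infty.
\end{equation}

\subsection{The dichotomy}
Here and in Section \ref{s9}, $K=K_1$ and $p\ne2$.

\begin{lemma}\label{dich}
For each $q\in(s_0,p)$, either $\cH_q=K$ or $\cH_q=\V$.
\end{lemma}
\begin{proof}
The set $\cH_q$ is invariant under $D_\la$ and $O(n)$, and contains every admissible segment whose endpoints it contains. Let $Z=(\xi,\sigma)\in\cH_q\setminus K$.

We may assume that $\xi$ and $\sigma$ are parallel. Otherwise $\pi(Z)\ne|\xi|^p$ or $\pi(Z)\ne|\sigma|^{p'}$, by the equality case of Young's inequality. Average $Z$ with its image under the orthogonal map that fixes $\xi$, respectively $\sigma$, and reverses its orthogonal complement. The result lies in $\cH_q\setminus K$ and has parallel components.

Join $Z$ to a nonzero point of $K$ by a vertical or horizontal segment. This segment contains a nonzero point of $K_a$ for some positive $a\ne1$. By invariance, $K_a\subset\cH_q$.

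Take $\nu\in\cY_q$ supported in $K$ with barycentre $(e,ae)$, where $|e|=1$. Its image under $(\xi,\sigma)\mapsto(\xi,a^j\sigma)$ lies in $\cY_q$, is supported in $K_{a^j}$, and has barycentre $(e,a^{j+1}e)$. By induction and \eqref{jensen}, $c_q\le C_j[\,\cdot\,]^q$ on $K_{a^j}$ for every $j$. By \eqref{contrast}, Lemma \ref{stair} applies to $K_1$ and $K_{a^j}$, in a suitable order, when $j$ is large. It bounds $g_{q,M}$ on $\{[Z]\le1\}$ independently of $M$. So $\cH_q=\V$.
\end{proof}

The next lemma is where the nonlinearity enters. The idea is that a nonzero oscillating solution would change the response of the equation to a small imposed gradient.

\begin{lemma}\label{rigid}
Suppose $\cH_q=K$. If $\nu\in\cY_q$ and $d$ is bounded on the support of $\nu$, then $\nu\in\cY_p$.
\end{lemma}
\begin{proof}
Extend the fields $Z_k=\bar\nu+Y_k$ of Lemma \ref{approx} periodically. They are bounded in $\LL^q$, and $(d(Z_k)-C)_+\to0$ in $L^q$ for some $C$. So we can write
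\[
Z_k=(\zeta_k,A(\zeta_k))+E_k+R_k,
\]
where the $E_k$ are uniformly bounded, each $R_k$ is bounded, and $R_k\to0$ in $\LL^q$. For $\xi\in\R^n$, Lemma \ref{energy}(ii) gives a periodic pair
\[
W_k^\xi=(\zeta_k^\xi,A(\zeta_k^\xi))+R_k
\]
whose first component has mean $\xi$. Apply \eqref{dc} to $W_k^\xi-Z_k$, in which $R_k$ cancels. This gives
\[
\fint\Gamma(\zeta_k,\zeta_k^\xi)\le C_\xi\fint\big(1+|\zeta_k^\xi-\zeta_k|+|A(\zeta_k^\xi)-A(\zeta_k)|\big)\le C_\xi\Big(1+\fint|\zeta_k^\xi|^{s_0}\Big).
\]
Since $q>s_0$, \eqref{gap} and Young's inequality yield
\begin{equation}\label{rel}
\fint|\zeta_k^\xi|^q+\fint\Gamma(\zeta_k,\zeta_k^\xi)\le C_\xi.
\end{equation}

Pass to a subsequence along which $(\zeta_k,\zeta_k^0)$ converges in law to a random vector $(\zeta,\zeta^0)$. For a given $\xi$, take a further subsequence along which $(\zeta_k^0,\zeta_k^\xi)$ converges in law to $(\zeta^0,\zeta^\xi)$. The law of $(\zeta^\xi,A(\zeta^\xi))$ is the limit of the laws of $W_k^\xi$. So it lies in $\cY_q$, and its barycentre lies in $\cH_q=K$. Therefore
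\begin{equation}\label{resp}
\E\zeta^\xi=\xi,\qquad\E A(\zeta^\xi)=A(\xi),\qquad\E\,\Gamma(\zeta^\xi,\zeta^0)\le|\xi|^p.
\end{equation}
The last inequality follows from \eqref{dc} for $W_k^\xi-W_k^0$ and Fatou's lemma.

We claim that $\zeta^0=0$ almost surely. First let $p>2$. Put $\ve=|\xi|>0$ and $X=(\zeta^\xi-\zeta^0)/\ve$. By \eqref{resp} and \eqref{gap}, for each $\delta>0$,
\[
|\E X|=1,\qquad\E|X|^p\le C,\qquad\E\big[|X|^p;\zeta^0=0\big]\le1,\qquad\E\big[|X|^2;|\zeta^0|>\delta\big]\le C(\ve/\delta)^{p-2}.
\]
H\"older's inequality gives
\[
1\le\E|X|\le\mathbb P(\zeta^0=0)^{1/p'}+C\,\mathbb P(0<|\zeta^0|\le\delta)^{1/p'}+C(\ve/\delta)^{(p-2)/2}.
\]
The law of $\zeta^0$ does not depend on $\xi$. Letting $\ve\to0$ and then $\delta\to0$ proves the claim.

If $p<2$, note that $A^{-1}(\sigma)=|\sigma|^{p'-2}\sigma$ with $p'>2$, and that $|\xi|^p=|A(\xi)|^{p'}$. So the same argument applies to $A(\zeta^\xi)$ and $A(\zeta^0)$, with $p'$ in place of $p$.

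By \eqref{rel}, $\E|\zeta|^p=\E\,\Gamma(\zeta,\zeta^0)<\infty$. Since $[Z_k]\le C(1+|\zeta_k|+[R_k])$, it follows that $\nu\in\cY_p$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s9}

Define
\[
q_*=\sup\{q\in(s_0,p):\cH_q=\V\}.
\]
Lemma \ref{stair} with $a=b=1$ gives $q_*\ge\bar q(p)$, and Lemma \ref{improve} gives $q_*<p$. By Lemmas \ref{open} and \ref{dich},
\begin{equation}\label{hulls}
\cH_q=\V\quad\text{for }s_0<q<q_*,\qquad\qquad\cH_q=K\quad\text{for }q_*\le q<p.
\end{equation}
Fix $s\in(s_0,q_*)$. We first examine the estimate
\begin{equation}\label{est}
\int[Z]^q\le C\int d(Z)^q\qquad\text{for all test pairs }Z.
\end{equation}

\begin{claim}\label{holds}
Estimate \eqref{est} holds for $q_*<q<p$.
\end{claim}
\begin{proof}
Fix $\gamma\in(q_*,q)$. We first show that, for all test pairs,
\begin{equation}\label{tail}
m(t)\le2t^{-\gamma}m(1)\ \text{ for all }t\ge1\quad\Longrightarrow\quad m(1)\le C\int\min\{d(Z)^s,d(Z)^p\}.
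\end{equation}
Suppose that there is no such $C$. Then there are $Z_k$, with tail functions $m_k$, that satisfy the hypothesis, while the last integral is $o(m_k(1))$.

Take $Z_k'$ and $O_k'$ from Lemma \ref{trunc} at level $1$, and enlarge $O_k'$ to have measure exactly $Cm_k(1)$. The law $\nu_k$ of $Z_k'$ on $O_k'$ belongs to $\cY$. Since $[Z_k-Z_k']\le C$, we have $\nu_k\{[Z]>t\}\le Ct^{-\gamma}$. So a subsequence converges, with its $s$-moments, to some $\nu\in\cY_{q_*}$. Moreover $d(Z_k')\le C(1+d(Z_k))$ and $|\{d(Z_k)>1\}|=o(m_k(1))$. Hence $d$ is bounded on the support of $\nu$, and Lemma \ref{rigid} gives $\nu\in\cY_p$.

For large $t$, the set $\{[Z_k]>t\}$ lies in $O_k'$, and $[Z_k]\simeq[Z_k']$ on it. Therefore
\begin{equation}\label{decay}
\limsup_{k\to\infty}\frac{t^pm_k(t)}{m_k(1)}\le C\int_{\{[Z]\ge ct\}}[Z]^p\,d\nu\longrightarrow0\qquad\text{as }t\to\infty.
\end{equation}
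On the other hand, $[Z]^p\le C\pi(Z)+Cd(Z)^p$ and $d(Z)\le[Z]$. So Lemma \ref{level} gives, for fixed $t\geq1$,
\[
m_k(1)\le\int_{\{[Z_k]\le t\}}[Z_k]^p+t^pm_k(t)\le Ct^pm_k(t)+o(m_k(1)).
\]
This contradicts \eqref{decay} and proves \eqref{tail}.

Now let $Z$ be a test pair and $\la>0$. Choose $\mu\ge\la$ with $\mu^\gamma m(\mu)\ge\frac12\sup_{t\ge\la}t^\gamma m(t)$. Apply \eqref{tail} at level $\mu$, using \eqref{scale}. Writing $d=d(Z)$, we get
\[
\la^\gamma m(\la)\le2\mu^\gamma m(\mu)\le C\int\min\{d^\gamma,\mu^{\gamma-p}d^p\}\le C\int\min\{d^\gamma,\la^{\gamma-p}d^p\}.
\]
Multiply by $\la^{q-\gamma-1}$ and integrate over $\la>0$ to obtain \eqref{est}.
\end{proof}

\begin{claim}\label{fails}
Estimate \eqref{est} fails for $q=q_*$.
\end{claim}
\begin{proof}
Suppose it holds, and apply it to the test pair $Z-Z'$ of Lemma \ref{trunc}. This pair equals $Z$ outside $O'$ and satisfies $[Z-Z']\le C\la$. Hence
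\[
\int_{\{[Z]\le\la\}}[Z]^{q_*}\le C\int_{\{[Z]\le\la\}}d(Z)^{q_*}+C\la^{q_*}m(\la).
\]
Lemma \ref{absorb}, with $L\to0$, gives \eqref{est} for some $q<q_*$.

For this $q$, apply Lemma \ref{ci} to a test pair $Z^0$ with potential $w\not\equiv0$ and to $\eta<\|w\|_\infty$. The partial sums $Z^j$ are test pairs with $d(Z^j)\to0$ in $L^q$. By \eqref{est}, they tend to $0$. But their potentials converge uniformly to a nonzero function with bounded support, which is a contradiction.
\end{proof}

\subsection{Proof of (a)}
Let $Y$ be a test pair in $\Om_T$ with potential $w$. Apply Lemma \ref{ci} to $Z^0=(h,A(f))+Y$. The pair $Y+\sum Y_j=(\nabla u,G)$ satisfies $G=A(\nabla u+h)-A(f)$. So $u=w+\sum w_j$ is a continuous very weak solution of class $q$, and $\|u-w\|_\infty<\eta$. Any $w=\partial_1\phi$ with $\phi\in C_c^\infty(\Om_T)$ can be used, with flux $\phi_te_1$. Hence there are infinitely many solutions.

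\subsection{Proof of (b)}
Put $q=q_*$ and $r=q/(p-1)$. The map $f\mapsto F=A(f)$ is a homeomorphism from $L^q$ onto $L^r$. For a cube $U\subset\Om_T$ and $M\in\mathbb N$, let $\mathcal S_{U,M}$ be the set of $F\in L^r(\Om_T)$ for which $u_t=\dv(A(\nabla u)-F)$ has a solution in $U$ with $\fint_U|\nabla u|^q\le M$. Countably many cubes suffice, so it is enough to show that $\mathcal S_{U,M}$ is nowhere dense. Suppose that its closure contains a ball centred at $F_0$.

By homogeneity and compactness, $|A(\xi)-\sigma|^{1/(p-1)}\le\ve[Z]+C_\ve d(Z)$ for every $\ve>0$. Let $L$ be large. By Claim \ref{fails} and \eqref{scale}, there is a test pair $Y=(\nabla w,G)$ in a box such that $\fint|\nabla w|^q=L$, while $E=A(\nabla w)-G$ has $\fint|E|^r$ as small as we wish. Extend $Y$ periodically, and put $Y_k=Y(kx,k^2t)=(\nabla w_k,G_k)$ and $E_k=E(kx,k^2t)$.

We may arrange that $\fint|E|\le1$ and that $F_0+E_k$ lies in the ball for large $k$. Choose $F_k\in\mathcal S_{U,M}$ with $F_k-F_0-E_k\to0$ in $L^r$, and let $u_k$ be corresponding solutions. The pairs $Z_k=(\nabla u_k,A(\nabla u_k)-F_k)$ are bounded in $\LL^q(U)$.

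Along a subsequence, $(\nabla u_k,\nabla w_k,E_k)$ generates a Young measure. At a point $z$, regard it as the law of a random vector $(\zeta,\zeta',E')$. For a.e.\ $z$, the vector $(\zeta',E')$ has the law of $(\nabla w,E)$. By Lemma \ref{local} for $Z_k$ and $Z_k-Y_k$, and by translation invariance, the laws of
\[
\big(\zeta,\,A(\zeta)-E'\big)\qquad\text{and}\qquad\big(\zeta-\zeta',\,A(\zeta)-A(\zeta')\big)
\]
belong to $\cY_q$ for a.e.\ $z$. By Fatou's lemma, we can fix such a $z$ with $\E|\zeta|^q\le M$.

Since $E'$ is bounded, \eqref{hulls} and Lemma \ref{rigid} show that the first law is in $\cY_p$. Since $\zeta'$ is bounded, so is the second. We have $\E\zeta'=0$ and $\E A(\zeta')=\fint E$. So \eqref{dcnu} gives
\[
\E\,\Gamma(\zeta,\zeta')=\Big\langle\E A(\zeta)-\fint E,\ \E\zeta\Big\rangle\le C(M).
\]
By \eqref{gap}, $L=\E|\zeta'|^q\le C(M)$, with a constant independent of $L$. This is false for large $L$.

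\subsection{Proof of (c)}
Let $\Om=\prod(0,\ell_i)$ and $P=T+k$. Truncate $f,h$ as in Section \ref{s7}, and extend $f_k,h_k$ by zero to $\Om\times(0,P)$. Extend them in $x$ with the symmetries of the gradient of a function that is odd across every hyperplane $x_i\in\ell_i\mathbb Z$. Extend them in $t$ so that they change sign under $t\mapsto t+P$.

Lemma \ref{energy}(ii), with $\xi=0$ and $R=-(h_k,A(f_k))$, gives a periodic pair
\[
Z_k=\big(\nabla u_k,\ A(\nabla u_k+h_k)-A(f_k)\big),
\]
where $u_k$ has zero spatial mean. By uniqueness, $u_k$ is odd across these hyperplanes and changes sign under $t\mapsto t+P$. Thus $u_k(t)\in W_0^{1,p}(\Om)$ and $Z_k$ has mean zero. By Lemmas \ref{local} and \ref{approx}, Claim \ref{holds} applies to its law, and so
\begin{equation}\label{box}
\int_{\Om\times(0,P)}[Z_k]^q\le C\int_{\Om_T}(|f|^q+|h|^q).
\end{equation}

The data vanish for $-k<t<0$. There $t\mapsto\int_\Om|u_k|\,dx$ is non-increasing. To see this, mollify in $x$, test with $u_k(\ve^2+u_k^2)^{-1/2}$ over a spatial period, and pass to the limit. By \eqref{box} and the Poincar\'e and H\"older inequalities,
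\[
\int_{\Om\times(-1,0)}|u_k|\le\frac1k\int_{\Om\times(-k,0)}|u_k|\le Ck^{-1/q}\to0.
\]

Let $(\nabla u,G)$ be a weak limit of $Z_k$ on $\Om\times(-1,T)$, with Young measure $(\nu_z)$, and put $f=h=0$ for $t<0$. For a.e.\ $z$, the translate of $\nu_z$ by $(h(z),A(f(z)))$ lies in $\cY_q$ and is supported in $K$. By \eqref{hulls}, $G=A(\nabla u+h)-A(f)$. Since $u=0$ and $G=0$ for $t<0$, the function $u$ is a very weak solution of \eqref{main}. Estimate \eqref{CZ} follows from \eqref{box}. \qed

\section{Proof of Theorem \ref{thm3}}\label{s10}

We seek solutions of the form $u_\pm=v\pm w$, using Section \ref{s8} with $N=2$. Write the points of $\V$ as $(Z;X)$, where $Z=(\xi,\sigma)$ belongs to $w$ and $X=(\zeta,\sigma')$ belongs to $v$. Take
\[
K=\{(Z;X):2\sigma=A(\zeta+\xi)-A(\zeta-\xi)\}.
\]
This set is closed and invariant under $D_\la$.

\begin{claim}
For this $K$, we have $\cH_q=\V$ for every $q\in(s_0,p)$.
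\end{claim}
\begin{proof}
Let $|\xi|=1$. If $\zeta=t\xi$, the constraint reads
\[
\sigma=\tfrac12\big(|t+1|^{p-2}(t+1)-|t-1|^{p-2}(t-1)\big)\xi.
\]
If $\zeta\perp\xi$ and $|\zeta|=|t|$, it reads $\sigma=(1+t^2)^{(p-2)/2}\xi$. Both coefficients are even in $t$ and equal $1$ at $t=0$. As $t\to\infty$, both tend to $\infty$ if $p>2$ and to $0$ if $p<2$.

Let $I=(1,\infty)$ if $p>2$ and $I=(0,1)$ if $p<2$. For $a\in I$, the constraint with $\sigma=a\xi$ is therefore satisfied by a bounded set of $\zeta$ whose convex hull contains a ball of radius $\rho(a)>0$ about $0$. Since $c_q$ is convex in $\zeta$ and homogeneous,
\[
c_q(Z;X)\le C(a)\big(|\xi|^q+[X]^q\big)\qquad\text{whenever }Z\in K_a\text{ and }|\zeta|\le\rho(a)|\xi|.
\]

By \eqref{contrast}, there are $a,b\in I$ and $y>0$ with $q<\Theta(a,b,y)$. The function
\[
g(Z)=\sup_{[X]\le\delta}g_{q,M}(Z;X)
\]
satisfies the hypotheses of Lemma \ref{stair}. For small $\delta$, the right side of that lemma is bounded independently of $M$. So $c_q$ is finite near the origin, and hence everywhere by homogeneity.
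\end{proof}

Apply Lemma \ref{ci} in $\Om_T$, with small $\eta$, to a test pair whose first potential is not identically zero. We obtain continuous functions $w\not\equiv0$ and $v$ in $L^q(0,T;W^{1,q}_0(\Om))$, and fluxes $G,G'\in L^{q/(p-1)}$. With $u_\pm=v\pm w$, they satisfy
\[
w_t=\dv G,\qquad v_t=\dv G',\qquad 2G=A(\nabla u_+)-A(\nabla u_-).
\]
The first two equations hold with zero initial data, because all fields are limits of test pairs. Define $f\in L^q(\Om_T)$ by
\[
A(f)=\tfrac12\big(A(\nabla u_+)+A(\nabla u_-)\big)-G'.
\]
Then $A(\nabla u_\pm)-A(f)=G'\pm G$. So $u_+\ne u_-$ are both very weak solutions of class $q$. \qed

\end{document}
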